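\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\NL}{\mathcal N}
\newcommand{\M}{\mathcal M_{\mathrm{loc}}}
\newcommand{\one}{\mathbf 1}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\norm}[1]{\left\|#1\right\|}

\title[Maximal averages over self-similar measures]{Maximal averages over self-similar and self-conformal measures on the line}
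\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the maximal operator formed from all dilates of a
self-similar measure on the real line is bounded on $L^p$ for large $p$
whenever the measure has power Fourier decay. This covers all
contraction ratios outside a set of Hausdorff dimension zero. The same
bound holds, with no Fourier hypothesis, for nonaffine analytic iterated
function systems outside one explicit family; continued fraction Cantor
measures are examples. All these measures therefore differentiate $L^p$,
which settles for them a problem recorded by \L aba and going back to
Aversa and Preiss. Some hypothesis is necessary, since almost every
translate of the middle-thirds measure fails to differentiate indicator
functions. We compose each selected dilation
with a second map and pass to a linear problem for curves in the plane.
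The smoothing estimate needed there is proved for fractal measures of
arbitrarily small dimension by comparing pairs of polynomial curves.
\end{abstract}
\maketitle

\section{Introduction}

Let $\mu$ be a compactly supported Borel probability measure on $\R$.
For $r>0$, put
\begin{equation}\label{eq:average}
 \A_rf(x)=\A_r^\mu f(x)=\int f(x+ry)\,d\mu(y).
\end{equation}
The full and the local maximal operators are
\begin{equation}\label{eq:maximal}
 \mathcal M_\mu f(x)=\sup_{r>0}\A_r|f|(x),\qquad
 \M f(x)=\sup_{1\leq r\leq2}|\A_rf(x)|.
\end{equation}
We say that $\mu$ \emph{differentiates} $L^p$ if $\A_rf\to f$ almost
everywhere as $r\to0$, for every Borel function $f\in L^p(\R)$.

\L aba and Pramanik \cite{LP} constructed random singular measures for
which $\mathcal M_\mu$ is bounded on $L^p$. In
\cite[Section~1.6]{Laba}, \L aba records as open the problem of deciding
whether self-similar measures differentiate $L^p$ for large finite $p$,
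and traces the middle-thirds case to Aversa and Preiss. Keleti
\cite[Section~3]{Keleti} discusses its geometric form: given a Cantor
set, can a null set contain a scaled copy of it around every point? To
our knowledge, no $L^p$ bound for $\mathcal M_\mu$ with $p<\infty$ has
been available for any singular self-similar or self-conformal measure.

An \emph{analytic system} is a finite family $(\phi_i)_{i\in\Sigma}$ of
maps of a compact interval $I$ into itself, real analytic near $I$, with
$0<|\phi_i'|<1$ on $I$ and with no common fixed point. Given weights
$q_i>0$ of sum one, its \emph{stationary measure} is the probability
measure satisfying $\mu=\sum_iq_i(\phi_i)_*\mu$. If every $\phi_i$ is
affine, the system is \emph{affine} and $\mu$ is \emph{self-similar}.
The system is of \emph{power type} if there are $y_0\notin I$ and
constants $b_i,\rho_i$ such that
$|\phi_i(y)-y_0|=b_i|y-y_0|^{\rho_i}$ for all $i$.

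\begin{theorem}\label{thm:main}
Let $\mu$ be a stationary measure of an analytic system. Assume that
one of the following holds.
\begin{enumerate}
\item[(a)] The system is affine, and
$|\widehat\mu(\xi)|\leq C|\xi|^{-\beta}$ for some $\beta>0$.
\item[(b)] The system is neither affine nor of power type.
\end{enumerate}
Then there is $p_0<\infty$ such that
\begin{equation}\label{eq:main}
 \norm{\mathcal M_\mu f}_p\leq C_p\norm f_p\qquad(p_0<p<\infty).
\end{equation}
Consequently $\mu$ differentiates $L^p$ for these $p$. Moreover, a Borel
set that contains a copy $x+r(x)\supp\mu$, $r(x)>0$, for every $x$ in a
set of positive measure has positive measure.
\end{theorem}

There is no separation condition and no lower bound on the dimension of
$\mu$. Both hypotheses are invariant under translation of $\mu$.

\begin{corollary}\label{cor:examples}
The conclusions of Theorem~\ref{thm:main} hold for the following
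measures and all their translates.
\begin{enumerate}
\item[(i)] Every self-similar measure whose vector of contraction ratios
lies in $(0,1)^\Sigma$ outside a fixed set of Hausdorff dimension zero.
In particular, the Cantor measure given by the law of $\sum_j\pm\rho^j$,
for all $\rho\in(0,1/2)$ outside a set of dimension zero.
\item[(ii)] The law of a continued fraction whose digits are independent,
identically distributed, bounded, and nonconstant.
\item[(iii)] The image under $y\mapsto y^2$ of the middle-thirds Cantor
measure on $[1,2]$.
\end{enumerate}
\end{corollary}

Two large digits in (ii) give explicit examples of arbitrarily small
dimension. The Fourier hypothesis in (a) cannot simply be removed, as an
elementary sweeping-out construction shows. Let $K_{1/3}\subset[0,1]$ be
the middle-thirds set.

\begin{proposition}\label{prop:negative}
Suppose that $(3^ja)_{j\geq0}$ is dense modulo one, as it is for almost
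every $a$, and let $\mu$ be the Cantor measure on $a+K_{1/3}$. Then
$\mu$ differentiates no $L^p$, and $\mathcal M_\mu$ is unbounded on
$L^p$ for every $p<\infty$.
\end{proposition}

We do not decide the problem for the middle-thirds measure in its
standard positions, such as $a=0$ or $a=1$. Nor do we treat the other
self-similar measures without power decay, or systems of power type. Our
$p_0$ is large, and we make no claim about the optimal range.

Theorem~\ref{thm:main} follows from a gain at high frequency. Fix a
smooth $\psi$ supported in $\{1/4\leq|\xi|\leq4\}$, and let $\Delta_N$
be the Fourier multiplier with symbol $\psi(\xi/N)$.

\begin{proposition}\label{prop:frequency}
Under the hypotheses of Theorem~\ref{thm:main}, there are $\epsilon>0$
and $2\leq p_0<\infty$ such that
\begin{equation}\label{eq:frequency}
 \norm{\M\Delta_Nf}_p\leq C_pN^{-\epsilon/p}\norm f_p
 \qquad(N\geq2,\ p_0<p<\infty).
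\end{equation}
\end{proposition}

Already at the single radius $r=1$, \eqref{eq:frequency} forces power
decay of $\widehat\mu$. Thus, for self-similar measures, hypothesis (a)
is equivalent to \eqref{eq:frequency}.

The reduction to bounded inputs and the use of a multi-parameter linear
estimate follow Wei's work \cite{Wei} on the bilinear
circular maximal operator, whose composition step resembles ours. On the line, a measurable radius selector
produces only a one-parameter family of curves, too thin for linear
smoothing to give a gain. Wei composes the selected curves with a second
family of maps. The composite curves have more independent parameters,
and a linear theorem in the plane applies to them with no regularity of
the selector. Since the inputs are bounded, degenerate pieces can be
discarded by sublevel estimates, and any power gain suffices for
interpolation.

Wei's second map is another selected curve, supplied by $TT^*$. Our
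selected maps $y\mapsto x+r(x)y$ lie in a group, so composing two of
them creates no new parameter. We compose instead with a branch $\phi_w$
of the system. In case (b), the new parameter is $\phi_w''/\phi_w'$. In
case (a), we compose with the translations from one convolution factor
of $\mu$. This enlarges the family unless the selector concentrates on
few radii, and Fourier decay handles those radii. The linear theorem
used in \cite{Wei} concerns smooth densities, so we prove a substitute
for fractal measures. Its proof turns on a kernel that pairs two curves
through a common variable, as the kernel in \cite{Wei} does.

\subsection*{Related work}
Rubio de Francia's maximal theorem \cite{RdF} requires Fourier decay of
order greater than $1/2$, which no singular measure on the line has.
The random measures of \cite{LP} have dimension greater than $2/3$.
Shmerkin and Suomala \cite{SS} reached every dimension greater than
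$1/2$, again with random measures, and obtained sharp exponents in some
cases. For self-similar measures with $\Lambda(p)$ digit sets, \L aba
\cite{Laba} proved maximal bounds with a small loss of derivatives.
Hochman \cite{Hochman} bounded from below the dimension of unions of
scaled Cantor sets. More recently, Cohen, Shmerkin, Wang, and Zakharov
\cite{CSWZ}, building on Orponen and Shmerkin \cite{OS}, proved
Marstrand's dimension formula for uniformly perfect measures of
directions. That formula gives full dimension for the unions in
Theorem~\ref{thm:main}, but not positive measure. Brokering Pinilla,
Iosevich, and Krause \cite{BIK} proved differentiation along the radii
$b^{-k}$ for base-$b$ Cantor measures having zero as a digit.

For smooth densities, estimates like our Lemma~\ref{lem:linear} are due
to Wolff \cite{Wolff} and to Chen, Guo, and Yang \cite{CGY}. For fractal
measures, the closest result we can cite is \cite{CSWZ}. Our proof is
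modeled on the counting argument of Erd\H os and Kahane
\cite{Erdos,Kahane}, and on the gain at each scale in Dolgopyat's method
\cite{DJ}. Several other devices are borrowed. The disintegration of a
self-similar measure into convolutions is from \cite{GSSY}, and the use
of two convolution factors for different purposes is as in
\cite{Shmerkin}. The bound \eqref{eq:flattening} is a variant of a
theorem of Tsujii \cite{Tsujii}. The dichotomy in the proof of
Lemma~\ref{lem:sublevel} is familiar from work on Fourier decay
\cite{ARW,BS}.

\subsection*{Conventions}
Our Fourier transform is $\widehat f(\xi)=\int f(x)e^{-ix\xi}\,dx$, and
the spectrum of $f$ is the support of $\widehat f$. A continuous function
on $\R$ \emph{has frequency $N$} if its spectrum lies in
$\{N/4\leq|\xi|\leq4N\}$. Dilating $\mu$ affects neither
Theorem~\ref{thm:main} nor Proposition~\ref{prop:frequency}, so in
proving them we assume $I\subset[-1,1]$. For a word $w=i_1\cdots i_n$,
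write $|w|=n$, $\phi_w=\phi_{i_1}\circ\dots\circ\phi_{i_n}$, and
$q_w=q_{i_1}\cdots q_{i_n}$. Positive constants $c,C$ may depend on the
system and on parameters already fixed. They never depend on $N$, on a
word, or on a radius selector.

\section{A linear smoothing estimate for fractal measures}\label{sec:linear}

A \emph{filtered variable} is a random variable $Y:\Omega\to[-1,1]$
together with finite partitions $\F_0=\{\Omega\},\F_1,\F_2,\ldots$ into
sets of positive probability, each refining the preceding one, such that
$\operatorname{diam}Y(A)\leq2^{1-k}$ for $A\in\F_k$. Fix an integer
$D\geq1$. We call the level $k$ \emph{$\gamma$-spread} if
\begin{equation}\label{eq:spread}
 \PP\big(|Y-t|\leq\gamma2^{-k}\,\big|\,A\big)\leq\frac1{2D}
 \qquad(t\in\R,\ A\in\F_k).
\end{equation}
We shall need to allow a few levels where this fails. Given an integer
$L$ and $N\geq8$, put $K=\lceil L^{-1}\log_2N\rceil$ and divide the
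levels $0\leq k<KL$ into $K$ consecutive blocks of length $L$. A block
is \emph{regular} if all its levels are $2^{-\sqrt L}$-spread. Let
$b(L,N)$ be the number of irregular blocks.

Identify a real polynomial $P(t)=\sum_{j=0}^DP_jt^j$ with its
coefficient vector in $\R^{D+1}$. Let $\mathcal B_N(R)$ be the family of
half-open grid cubes of side $1/N$ that meet $\R\times[-R,R]^D$. For a
measurable function $H$ on $\Omega\times\R$, define
\begin{equation}\label{eq:T}
 T_YH(P)=\int_\Omega H\big(\omega,P(Y(\omega))\big)\,d\PP(\omega).
\end{equation}

\begin{lemma}[Smoothing along polynomial curves]\label{lem:linear}
Let $D\geq1$ and $\eta>0$. For every sufficiently large $L$ there is an
even integer $p$ with the following property. If $Y$ is a filtered
variable, $N\geq8$, and each $H(\omega,\cdot)$ has frequency $N$, then
\begin{equation}\label{eq:linear}
 \sum_{B\in\mathcal B_N(R)}\sup_{P\in B}|T_YH(P)|^p
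 \leq C\,2^{D^2L\,b(L,N)}N^{1+\eta}\,\E\norm{H(\omega,\cdot)}_p^p.
\end{equation}
The constant $C$ depends only on $D$, $\eta$, $L$, and $R$.
\end{lemma}

A bounded set of polynomials meets about $N^{D+1}$ cubes. When all
blocks are regular, the lemma says that the average is large on only
about $N^{1+\eta}$ of them, whatever the degree. A selector visits at
least about $N$ cubes, so we need to enlarge its family by a positive
power of $N$. The lemma is proved in Appendix~\ref{app:linear},
independently of the rest of the paper.

\section{The geometry of the branches}\label{sec:geometry}

\subsection{Cylinder measures}
Choose a complex neighborhood $U=\{z:\operatorname{dist}(z,I)<\delta_0\}$
on which the $\phi_i$ are holomorphic, the $\phi_i''$ are bounded, and
$0<\rho_-\leq|\phi_i'|\leq\rho_+<1$. Then $\phi_i(U)\subset U$. By
Cauchy's estimates, each derivative of $\phi_w$ is bounded on $I$
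uniformly in $w$. The \emph{nonlinearity} $\NL\phi=\phi''/\phi'$
satisfies
\begin{equation}\label{eq:chain}
 \NL(\phi\circ\widetilde\phi)
 =(\NL\phi\circ\widetilde\phi)\,\widetilde\phi'+\NL\widetilde\phi.
\end{equation}
Summing a geometric series gives, for all words $v,w$,
\begin{equation}\label{eq:distortion}
 |\NL\phi_w|\leq C,\qquad
 |\NL\phi_{vw}-\NL\phi_w|\leq C\rho_+^{|w|}\qquad\text{on }U.
\end{equation}
In particular, $|\phi_w'|$ is comparable to $|\phi_w(I)|$ throughout $I$.

We also recall the standard bound
\begin{equation}\label{eq:frostman}
 \mu(J)\leq C|J|^s\quad\text{for all intervals }J,\text{ with some }s>0.
\end{equation}
Two of the maps have different fixed points, so there are words $a,b$ of
a common length $m$ with $\phi_a(I)\cap\phi_b(I)=\emptyset$. If
$|J|<c\rho_-^n$ and $|w|\leq n$, then $J$ misses $\phi_{wa}(I)$ or
$\phi_{wb}(I)$. Reading a random word in groups of $m$ letters gives
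$\mu(J)\leq(1-\min_iq_i^m)^{\lfloor n/m\rfloor}$, which is
\eqref{eq:frostman}.

Give $\Omega=\Sigma^{\mathbb N}$ the product measure with weights $q_i$,
and let $\pi(\omega)$ be the point of
$\bigcap_n\phi_{\omega_1\cdots\omega_n}(I)$. It has law $\mu$. For a
word $v$, possibly empty, write $\phi_v(I)=[y_v-\ell_v,y_v+\ell_v]$ and
\[
 Y_v=(\phi_v\circ\pi-y_v)/\ell_v.
\]

\begin{lemma}\label{lem:cylinder}
Given $D$, $R$, and $\eta>0$, there are an even integer $p$ and a
constant $C$ such that, for every word $v$, every $N\geq8$, and every $H$
of frequency $N$ in its second variable,
\[
 \sum_{B\in\mathcal B_N(R)}\sup_B|T_{Y_v}H|^p
 \leq CN^{1+\eta}\,\E\norm{H(\omega,\cdot)}_p^p.
\]
\end{lemma}
\begin{proof}
Let $\F_k$ partition $\Omega$ according to the shortest prefix $u$ with
$|\phi_{vu}(I)|\leq2^{-k}|\phi_v(I)|$. This makes $Y_v$ a filtered
variable. By \eqref{eq:distortion}, $|\phi_{vu}'|\geq c2^{-k}\ell_v$ on
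$I$. Hence the probability in \eqref{eq:spread} is at most the
$\mu$-measure of an interval of length $C\gamma$. By
\eqref{eq:frostman}, all blocks are regular once $L$ is large,
independently of $v$. Apply Lemma~\ref{lem:linear}.
\end{proof}

\subsection{Overlap of the selected maps}
The next lemma says that, for most $y$, the map $x\mapsto x+r(x)y$ does
not compress Lebesgue measure by a power of the scale.

\begin{lemma}\label{lem:overlap}
For every $\eta>0$ there are $\kappa>0$ and $C$ with the following
property. Let $E\subset\R$ be a Borel set of finite measure, let
$r:E\to[1,2]$ be Borel, and let $N\geq8$. Put $h_y(x)=x+r(x)y$ and
\[
 m_N(x,y)=|\{x'\in E:|h_y(x')-h_y(x)|\leq1/N\}|.
\]
Then
\begin{equation}\label{eq:overlap}
 \int|\{x\in E:m_N(x,y)>N^{-1+\eta}\}|\,d\mu(y)\leq CN^{-\kappa}|E|.
\end{equation}
\end{lemma}
\begin{proof}
Take $p$ from Lemma~\ref{lem:cylinder} with $D=1$, $R=2$, and $\eta/2$
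in place of $\eta$. We claim that if each $H(y,\cdot)$ has spectrum in
$[-N,N]$, then
\begin{equation}\label{eq:lines}
 \int\sup_{1\leq r\leq2}\Big|\int H(y,x+ry)\,d\mu(y)\Big|^pdx
 \leq CN^{\eta/2}\int\norm{H(y,\cdot)}_p^p\,d\mu(y).
\end{equation}
The inner integral is a value of $T_{Y_\emptyset}$ at the polynomial
$x+ry_\emptyset+r\ell_\emptyset t$. Membership of this polynomial in a
cube of side $1/M$ confines $x$ to an interval of length $C/M$. Thus a
Littlewood--Paley piece of $H$ of frequency $M\geq8$ satisfies
\eqref{eq:lines} with constant $CM^{\eta/2}$. The piece of bounded
frequency satisfies it with constant $C$, since
$\|\sup_{|t|\leq2}|g(\cdot+t)|\|_p\leq C\|g\|_p$ for $g$ with spectrum
in a fixed interval. Summing the $L^p$ norms over dyadic $M\leq4N$
proves the claim.

Let $S_y$ be the union of the grid intervals $J$ of length $1/N$ with
$|h_y^{-1}(3J)|>N^{-1+\eta}$, where $3J$ is the union of $J$ and its two
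neighbors. Then $|S_y|\leq3N^{-\eta}|E|$, and $h_y(x)\in S_y$ whenever
$m_N(x,y)>N^{-1+\eta}$. Choose a Schwartz function $\varphi\geq0$ with
spectrum in $[-1,1]$ and $\varphi\geq1$ on $[-1,1]$. The function
$H(y,\cdot)=\one_{S_y}*N\varphi(N\cdot)$ is at least one on $S_y$. By
H\"older's inequality and \eqref{eq:lines}, the left side of
\eqref{eq:overlap} is at most
\[
 \int_E\int H(y,h_y(x))\,d\mu(y)\,dx
 \leq C|E|^{1-1/p}\big(N^{-\eta/2}|E|\big)^{1/p}.\qedhere
\]
\end{proof}

\subsection{Sublevel control of the nonlinearity}
The nonlinearity of $x+r\phi_w$ does not depend on $x$ or $r$, so no
selector can influence it. We show that it takes many values as $w$
varies.

\begin{lemma}\label{lem:sublevel}
Suppose that the system is neither affine nor of power type. There is
$\tau<1$ such that, for all $n\geq1$, $y\in I$, and $t\in\R$, the set
\[
 \mathcal W=\{w\in\Sigma^n:|\NL\phi_w(y)-t|\leq(\rho_-\rho_+)^n\}
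\]
satisfies $\sum_{w\in\mathcal W}q_w\leq C\tau^n$.
\end{lemma}
\begin{proof}
We may assume that $n$ is large. By \eqref{eq:distortion}, for every
left-infinite word $\alpha$ the nonlinearities of its suffixes converge
uniformly on $U$ to a holomorphic function $\NL_\alpha$.

\smallskip\noindent
\emph{Two of the limits differ.}
Suppose that $\NL_\alpha\ne\NL_{\alpha'}$. Their difference has finitely
many zeros in $I$, while $\supp\mu$ is infinite. It therefore has no
zero on some cylinder $\phi_u(I)$, and \eqref{eq:chain} shows that
$\NL_{\alpha u}-\NL_{\alpha'u}$ has no zero on $I$. Let $a,b$ be the
suffixes of $\alpha u$ and $\alpha'u$ of a sufficiently large length
$m$. By \eqref{eq:distortion}, $|\NL\phi_{va}-\NL\phi_{v'b}|\geq c$ on
$I$ for all words $v,v'$. A further use of \eqref{eq:chain} gives
\[
 |\NL\phi_{vaw}-\NL\phi_{v'bw}|\geq c\rho_-^{|w|}\qquad\text{on }I.
\]
Hence, for any $w$, the set $\mathcal W$ cannot contain both a word
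ending in $aw$ and a word ending in $bw$. Reading from the right in
groups of $m$ letters bounds its weight by
$(1-\min_iq_i^m)^{\lfloor n/m\rfloor}$.

\smallskip\noindent
\emph{All the limits agree.}
Call the limit $\NL_*$, and choose an analytic $\Psi$ with $\Psi'>0$ and
$\NL\Psi=\NL_*$. Passing to the limit in \eqref{eq:chain} gives
$\NL(\Psi\circ\phi_i)=\NL\Psi$. Thus $\Psi\circ\phi_i=\rho_i\Psi+t_i$
for some constants $\rho_i,t_i$. Put
$g=\Psi''/(\Psi')^2=-(1/\Psi')'$. If $g$ were constant, then $\Psi$
would be affine or of the form $c_1\log|y-y_0|+c_2$, and the system
would be affine or of power type. So $g$ is a nonconstant analytic
function. Each set $\{y'\in I:|g(y')-t'|\leq\delta\}$ is then covered by
boundedly many intervals of length $C\delta^c$, uniformly in $t'$. By
\eqref{eq:frostman},
\begin{equation}\label{eq:gsublevel}
 \mu\{|g-t'|\leq\delta\}\leq C\delta^{cs}.
\end{equation}

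Let $\rho_w$ be the product of the $\rho_i$ along $w$. Then
\eqref{eq:chain} gives
\[
 \NL\phi_w(y)=\NL_*(y)-\rho_w\Psi'(y)\,g(\phi_w(y)),
\]
and $|\rho_w\Psi'(y)|=|\Psi'(\phi_w(y))\phi_w'(y)|\geq c\rho_-^n$. The
product $\rho_w$ takes at most $(n+1)^{\#\Sigma}$ values. Fix one of
them. There is then a number $t'$ such that
$|g-t'|\leq C\rho_+^n$ on $\phi_w(I)$ for each $w\in\mathcal W$ with
this value of $\rho_w$. By \eqref{eq:gsublevel}, these words have total
weight at most $C\rho_+^{csn}$. Summing over the values finishes the
proof.
\end{proof}

\subsection{Convolution factors of a self-similar measure}
An affine system has no nonlinearity. What it offers instead is a
convolution structure.

\begin{lemma}\label{lem:factors}
A self-similar measure can be written as
\begin{equation}\label{eq:factors}
 \mu=\E_\theta\big[\delta_{y_\theta}*\nu_{1,\theta}*\nu_{2,\theta}\big],
\end{equation}
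with random probability measures $\nu_{1,\theta},\nu_{2,\theta}$ that
have the following property. For each $\eta>0$ there are an even integer
$p$ and constants $\kappa,C>0$ such that, for every $N\geq8$, outside a
set of $\theta$ of probability at most $N^{-\kappa}$, both factors $\nu$
satisfy
\begin{align}
 \int_{-2}^2\norm{\A^\nu_rf}_p^p\,dr&\leq CN^{-1+\eta}\norm f_p^p
 \quad\text{for all $f$ of frequency }N,\label{eq:factorsmoothing}\\
 \int_{|\xi|\leq N}|\widehat\nu(\xi)|^p\,d\xi&\leq CN^\eta.
 \label{eq:flattening}
\end{align}
\end{lemma}
\begin{proof}
Let $\phi_1,\phi_2$ have different fixed points. The words $12$ and $21$
have the same weight and the same contraction ratio, and
$\phi_{12}-\phi_{21}$ is a nonzero constant $2\delta$. Draw independent
two-letter words $\alpha_1,\alpha_2,\ldots$ with weights $q_\alpha$, and
call $j$ \emph{marked} if $\alpha_j\in\{12,21\}$. Let $\theta$ be this
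sequence with $12$ and $21$ identified. The numbers
$d_j=|\delta\,\phi'_{\alpha_1\cdots\alpha_{j-1}}|$ depend only on
$\theta$. List those with $j$ marked as $s_1>s_2>\cdots$; almost surely
there are infinitely many. Conditionally on $\theta$, the coded point is
$y_\theta+\sum_l\varepsilon_ls_l$, with independent uniform signs
$\varepsilon_l$. Since $I\subset[-1,1]$, we have $\sum_ls_l\leq1$. Let
$\nu_{1,\theta}$ and $\nu_{2,\theta}$ be the laws of the sums over odd
and even $l$. This gives \eqref{eq:factors}.

Fix $\theta$, and let $\F_k$ reveal the signs $\varepsilon_l$ for which
$\sum_{l'\geq l}s_{l'}>2^{-k}$. Both sums become filtered variables.
Take $D=1$ and $\gamma=2^{-\sqrt L}$, and put
\[
 W_k=\big(\gamma2^{-k},(1-\rho_+)2^{-k}\big].
\]
If $s_l\in W_k$, then $\varepsilon_l$ is not revealed at level $k$, and
changing it moves the sum containing it by more than $2\gamma2^{-k}$.
So level $k$ is $\gamma$-spread for both sums as soon as $d_j\in W_k$
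for two marked indices $j$.

We have $\rho_-^2\leq d_{j+1}/d_j\leq\rho_+^2$. Cut the indices into
consecutive segments of length $\lfloor c\sqrt L\rfloor$. If $c$ is
small and $L$ is large, each set $\{j:d_j\in W_k\}$ contains two whole
segments. A block that is irregular for either sum thus produces a
segment with no marked index. Each segment is produced by at most two
blocks, and the $K$ blocks involve only the first $CKL$ segments. If $S$
counts the unmarked segments among these, then $b(L,N)\leq2S$ for both
sums. The segments are independent, and each is unmarked with
probability at most $e^{-c'\sqrt L}$. Hence, for large $L$,
\[
 \PP(S>\eta K/4)\leq e^{-\eta K/4}\,\E e^S
 \leq\exp\big(-\eta K/4+2CKLe^{-c'\sqrt L}\big)
 \leq e^{-\eta K/8}\leq N^{-\eta/(8L)}.
\]
Outside this event, $2^{Lb(L,N)}\leq CN^{\eta/2}$. Now
Lemma~\ref{lem:linear}, with $\eta/2$ in place of $\eta$, gives
\eqref{eq:factorsmoothing}, because each cube has area $N^{-2}$.

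Finally, take $f(u)=e^{iNu}\varphi(tu)$, where $\varphi\ne0$ is Schwartz
with compact spectrum. As $t\to0$, the ratio
$\|\A_r^\nu f\|_p/\|f\|_p$ tends to $|\widehat\nu(Nr)|$. Fatou's lemma
gives \eqref{eq:flattening}.
\end{proof}

\section{Bounded-input smoothing by a composition argument}\label{sec:bounded}

If $f$ has frequency $N\geq2$, the fundamental theorem of calculus in
$r$ and the bound $\|\partial_r\A_rf\|_2\leq4N\|f\|_2$ give
\begin{equation}\label{eq:L2}
 \norm{\M f}_2^2\leq CN\norm f_2^2.
\end{equation}
For bounded inputs, the set on which $\M f$ is not small obeys a much
better estimate.

\begin{proposition}\label{prop:bounded}
Under the hypotheses of Theorem~\ref{thm:main}, there are
$0<\epsilon<1$ and $C$ such that
\begin{equation}\label{eq:bounded}
 |\{\M f>3N^{-\epsilon}\}|\leq CN^{-\epsilon}\norm f_2^2
\end{equation}
whenever $f$ has frequency $N\geq2$, $\norm f_\infty\leq1$, and
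$\norm f_2\leq1$.
\end{proposition}

By \eqref{eq:L2} we may assume that $N$ is large. Write
$\lambda=N^{-\epsilon}$ and $E=\{\M f>3\lambda\}$; this is an open set
of finite measure. We shall use Bernstein's inequality
$\|f'\|_\infty\leq4N$ and the bound $\|f\|_p^p\leq\|f\|_2^2$ for
$p\geq2$. In both cases, $\epsilon$ is the last parameter to be chosen.

\begin{proof}[Proof in case \textup{(b)}]
For $x\in E$, let $r(x)$ be the first rational in $[1,2]$, in a fixed
enumeration, with $|\A_{r(x)}f(x)|>3\lambda$. Let $n$ be the largest
integer with $\rho_-^n\geq N^{-1/10}$. With $\tau$ from
Lemma~\ref{lem:sublevel}, fix $D\geq2$ and $\eta>0$ such that
\begin{equation}\label{eq:parameters}
 \rho_+^{n(D+1)}\leq N^{-2},\qquad \tau^n\leq N^{-4\eta}
\end{equation}
for all large $N$.

\smallskip\noindent
\emph{The composite curves.}
For $x\in E$ and $w,v\in\Sigma^n$, let $P^{x,w,v}$ be the Taylor
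polynomial of degree $D$ at $t=0$ of
\[
 t\longmapsto x+r(x)\phi_w(y_v+\ell_vt).
\]
By \eqref{eq:parameters}, the remainder is $O(N^{-2})$ on $[-1,1]$. The
nonconstant coefficients are bounded by a fixed $R$. Since
$\mu=\sum_{w,v}q_wq_v(\phi_{wv})_*\mu$,
\begin{equation}\label{eq:composition}
 \A_{r(x)}f(x)=\sum_{w,v}q_wq_v\,T_{Y_v}f(P^{x,w,v})+O(N^{-1}).
\end{equation}
Give the triples $(x,w,v)$ the measure $q_wq_v\,dx$, of total mass $|E|$.

Call a cube $B\in\mathcal B_N(R)$ \emph{active for $v$} if
$\sup_B|T_{Y_v}f|>\lambda$. Lemma~\ref{lem:cylinder} provides $p$ such
that, for each $v$,
\begin{equation}\label{eq:active}
 \#\{B\text{ active for }v\}\leq C\lambda^{-p}N^{1+\eta}\norm f_2^2.
\end{equation}

\smallskip\noindent
\emph{Removing the crowded triples.}
Put $N_1=N/(D+2)$. Call $(x,w,v)$ \emph{crowded} if the points $x'\in E$
for which $P^{x',w,v}$ lies in the same cube as $P^{x,w,v}$ have measure
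greater than $N_1^{-1+\eta}$. For every such $x'$ and every
$y\in\phi_{wv}(I)$,
\[
 |h_y(x')-h_y(x)|\leq(D+1)N^{-1}+CN^{-2}\leq1/N_1.
\]
So a crowded triple has $m_{N_1}(x,y)>N_1^{-1+\eta}$ for all
$y\in\phi_{wv}(I)$. By Lemma~\ref{lem:overlap}, the crowded triples have
measure at most $CN^{-\kappa}|E|$.

\smallskip\noindent
\emph{The gain from the new parameter.}
Fix $v$ and a cube $B$. The coefficients of $P=P^{x,w,v}$ satisfy
\[
 2P_2=\ell_vP_1\,\NL\phi_w(y_v),\qquad
 |\ell_vP_1|=r(x)\ell_v^2|\phi_w'(y_v)|\geq c\rho_-^{3n}.
\]
Suppose that $P^{x,w,v}$ and $P^{x',w',v}$ both lie in $B$. Subtracting
the two identities and using \eqref{eq:distortion}, we obtain
\[
 |\NL\phi_w(y_v)-\NL\phi_{w'}(y_v)|\leq CN^{-1}\rho_-^{-3n}
 \leq CN^{-7/10}\leq(\rho_-\rho_+)^n.
\]
By Lemma~\ref{lem:sublevel}, the words $w$ for which $P^{x,w,v}\in B$
for some $x$ have total weight at most $CN^{-4\eta}$. For each of them,
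the points $x$ with $P^{x,w,v}\in B$ and $(x,w,v)$ not crowded have
measure at most $CN^{-1+\eta}$. Together with \eqref{eq:active}, this
shows that the uncrowded triples with an active cube have measure at
most $C\lambda^{-p}N^{-2\eta}\|f\|_2^2$.

We have $|T_{Y_v}f|\leq1$ everywhere, and $|T_{Y_v}f|\leq\lambda$ on
inactive cubes. Integrating the modulus of \eqref{eq:composition} over
$E$ therefore gives
\[
 3\lambda|E|\leq\big(\lambda+CN^{-1}+CN^{-\kappa}\big)|E|
               +C\lambda^{-p}N^{-2\eta}\norm f_2^2.
\]
Choose $\epsilon<\min(\kappa,1)$ with $(p+2)\epsilon\leq2\eta$. For
large $N$ the first term on the right is at most $2\lambda|E|$, and
\eqref{eq:bounded} follows.
\end{proof}

\begin{proof}[Proof in case \textup{(a)}]
We apply Lemma~\ref{lem:factors} twice. First use $\eta=\beta/8$ and the
frequency $N^2$. Call the resulting exponent $p_1$, and put
$\epsilon_1=\beta/(4p_1)$. By \eqref{eq:flattening},
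\begin{equation}\label{eq:largespectrum}
 |\{|\xi|\leq N^2:|\widehat\nu_{1,\theta}(\xi)|>N^{-\epsilon_1}\}|
 \leq CN^{\beta/2}.
\end{equation}
Next use $\eta=\epsilon_1$ and the frequency $N$, and call the resulting
exponent $p$. Let $\Theta$ be the set of $\theta$ retained in both
applications, so that $\PP(\Theta^c)\leq2N^{-\kappa}$ for some
$\kappa>0$. Define
\[
 G_{\theta,r}=|\A_r^{\nu_{2,\theta}}f|^p,\qquad
 e(r)=\E_\theta\big[\one_\Theta\norm{G_{\theta,r}}_1\big].
\]
By \eqref{eq:factorsmoothing},
\begin{equation}\label{eq:e}
 \int_1^2e(r)\,dr\leq CN^{-1+\epsilon_1}\norm f_2^2.
\end{equation}
Take $\epsilon<\min(\kappa,1)$. We claim that, for every $r\in[1,2]$,
\begin{equation}\label{eq:fixedradius}
 |\{|\A_rf|>2\lambda\}|\leq C\lambda^{-2p}N^{-2\epsilon_1}e(r).
\end{equation}

If $e(r)>N^{-\beta}$, Fourier decay and $\|f\|_2\leq1$ give
$\|\A_rf\|_2^2\leq CN^{-2\beta}\leq CN^{-\beta}e(r)$. Since
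$2\epsilon_1\leq\beta$, this implies \eqref{eq:fixedradius}.

Suppose now that $e(r)\leq N^{-\beta}$. The part of \eqref{eq:factors}
coming from $\Theta^c$ contributes at most $\lambda$ to $|\A_rf|$, at
every point. By Jensen's inequality, $|\A_rf(x)|>2\lambda$ implies
\[
 J_r(x):=\E_\theta\big[\one_\Theta\,
       \A_r^{\nu_{1,\theta}}G_{\theta,r}(x+ry_\theta)\big]>\lambda^p.
\]
As $p$ is even, $G=G_{\theta,r}$ has spectrum in $[-4pN,4pN]$, and
$8pN\leq N^2$ for large $N$. Also $0\leq G\leq1$. Use Plancherel's
theorem, with the bound $|\widehat G|\leq\|G\|_1$ where $r\xi$ lies in
the set \eqref{eq:largespectrum}. For $\theta\in\Theta$ this gives
\[
 \norm{\A_r^{\nu_{1,\theta}}G}_2
 \leq N^{-\epsilon_1}\norm G_1^{1/2}+CN^{\beta/4}\norm G_1.
\]
Averaging in $\theta$, we find
\[
 \norm{J_r}_2\leq N^{-\epsilon_1}e(r)^{1/2}+CN^{\beta/4}e(r)
 \leq CN^{-\epsilon_1}e(r)^{1/2}.
\]
Chebyshev's inequality proves \eqref{eq:fixedradius}.

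Finally, $|\partial_r\A_rf|\leq4N$. So each $x\in E$ satisfies
$|\A_rf(x)|>2\lambda$ on an interval of radii in $[1,2]$ of length at
least $\lambda/(4N)$. Integrating \eqref{eq:fixedradius} and using
\eqref{eq:e} gives
$|E|\leq C\lambda^{-2p-1}N^{-\epsilon_1}\|f\|_2^2$. It remains to
require $(2p+2)\epsilon\leq\epsilon_1$.
\end{proof}

\section{Interpolation, summation, and differentiation}\label{sec:completion}

\subsection{From bounded inputs to Lebesgue spaces}
Put $p_0=3+1/\epsilon$. For $f$ as in Proposition~\ref{prop:bounded} we
have $\M f\leq1$, so \eqref{eq:L2} and \eqref{eq:bounded} give
\[
 \norm{\M f}_{p_0}^{p_0}
 \leq(3N^{-\epsilon})^{p_0-2}\norm{\M f}_2^2+|\{\M f>3N^{-\epsilon}\}|
 \leq CN^{-\epsilon}\norm f_2^2.
\]
This applies to $f=c\Delta_Ng$ if $|g|\leq\one_S$ and $S$ lies in a unit
interval. On functions supported in that interval, $\M\Delta_N$
therefore maps $L^{p_0,1}$ to $L^{p_0}$ with norm
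$O(N^{-\epsilon/p_0})$. Its $L^\infty$ norm is bounded. Real
interpolation proves \eqref{eq:frequency} for such functions.

\subsection{Summation in space}
For general $f$, put $f_k=f\one_{[k,k+1)}$. If $|x-k|\geq10$, the decay
of the kernel of $\Delta_N$ gives
$\M\Delta_Nf_k(x)\leq CN^{-1}|x-k|^{-2}\|f_k\|_p$. Consequently
\[
 \norm{\M\Delta_Nf}_{L^p([j,j+1))}
 \leq CN^{-\epsilon/p}\sum_k(1+|j-k|)^{-2}\norm{f_k}_p.
\]
Young's inequality on $\Z$ completes the proof of
Proposition~\ref{prop:frequency}.

\subsection{Summation over frequencies and radii}
We follow the usual argument of Bourgain \cite{Bourgain}. Let
$0\leq f\in C_c^\infty(\R)$, and let $f^{(l)}$, $l\in\Z$, be its smooth
Littlewood--Paley pieces, with spectra in
$\{2^{l-1}\leq|\xi|\leq2^{l+1}\}$. For $2^{-k}\leq r\leq2^{1-k}$, the
average $\A_r\sum_{l\leq k}f^{(l)}$ is dominated by a constant multiple
of the Hardy--Littlewood maximal function $M_{\mathrm{HL}}f$. Hence
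\[
 \mathcal M_\mu f\leq CM_{\mathrm{HL}}f+\sum_{j\geq1}\Big(\sum_{k\in\Z}
 \sup_{2^{-k}\leq r\leq2^{1-k}}|\A_rf^{(k+j)}|^p\Big)^{1/p}.
\]
Rescale \eqref{eq:frequency}, taking $\psi=1$ on
$\{1/2\leq|\xi|\leq2\}$. The $j$th summand has $L^p$ norm at most
$C2^{-j\epsilon/p}(\sum_l\|f^{(l)}\|_p^p)^{1/p}
\leq C2^{-j\epsilon/p}\|f\|_p$, because $p\geq2$. This proves
\eqref{eq:main} for smooth $f\geq0$.

Monotone convergence extends the bound to nonnegative lower
semicontinuous functions. If $f\in L^p$ is Borel, then $|f|$ has
everywhere a lower semicontinuous majorant whose norm is arbitrarily
close to $\|f\|_p$. Also $\mathcal M_\mu f$ is Lebesgue measurable,
since its superlevel sets are projections of Borel sets. Thus
\eqref{eq:main} holds in general. Differentiation follows from the
density of $C_c(\R)$ in $L^p$. If $B$ is a null Borel set, then
$\mathcal M_\mu\one_B=0$ almost everywhere, which gives the last
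assertion of Theorem~\ref{thm:main}.

\subsection{Examples}
\begin{proof}[Proof of Corollary~\ref{cor:examples}]
Solomyak \cite{Solomyak}, extending \cite{Erdos,Kahane}, proved that
there is a subset of $(0,1)^\Sigma$ of Hausdorff dimension zero outside
which every nonatomic self-similar measure with the given ratios has
power Fourier decay. This proves (i).

In a system of power type, $\NL\phi_i=(\rho_i-1)/(y-y_0)$ with a common
$y_0$. The measure in (ii) comes from the maps $\phi_a(y)=1/(a+y)$ on
$[1/(a_*+1),1]$, where $a_*$ is the largest digit. Their nonlinearities
$-2/(a+y)$ have different poles. The measure in (iii) comes from the
maps $(\sqrt y+t)^2/9$, $t\in\{2,4\}$, on $[1,4]$. Their derivatives lie
in $(0,5/9]$, and their nonlinearities $-t/(2y(\sqrt y+t))$ are not
rational. So hypothesis (b) holds in both cases.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:negative}]
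For $m\geq1$, choose $J_m$ such that every real number is at distance
less than $3^{-m}$ from $\{3^ja:0\leq j\leq J_m\}+\Z$. Put $n=J_m+m$ and
\[
 E_m=\{u:\operatorname{dist}(3^nu,K_{1/3}+\Z)<3^{-m}\}.
\]
This set is $1$-periodic and has density at most $3(2/3)^m$. Given $x$,
choose $j\leq J_m$ with $\operatorname{dist}(3^nx+3^ja,\Z)<3^{-m}$.
Since $3^jK_{1/3}\subset K_{1/3}+\Z$, the radius $r=3^{j-n}\leq3^{-m}$
satisfies $x+r(a+K_{1/3})\subset E_m$.

Let $E=[-1,2]\cap\bigcup_{m\geq10}E_m$. Then $|E\cap[0,1]|<1/2$, but
$\limsup_{r\to0}\A_r\one_E(x)=1$ for every $x\in[0,1]$. Thus
differentiation fails for $\one_E$, and no maximal bound with $p<\infty$
can hold.
\end{proof}

\appendix
\section{Proof of the linear smoothing estimate}\label{app:linear}

We prove Lemma~\ref{lem:linear} by averaging over $Y$ one block of
levels at a time, from fine to coarse. On a regular block, a polynomial
either loses a little amplitude or has almost perfectly aligned partial
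averages. A small loss is decisive when $p$ is large. Alignment, on the
other hand, can hold for essentially only one refinement of a given
polynomial. Put $d=D+1$ and $\gamma=2^{-\sqrt L}$. Until the last
subsection, $c$ and $C$ depend only on $D$. We use the parameters
\begin{equation}\label{eq:sigma}
 \sigma=c_0\gamma^{2D},\qquad p=2\lceil C_0L^3\sigma^{-2}\rceil,\qquad
 \Lambda=2^{D^2L},
\end{equation}
where $c_0$ is sufficiently small and $C_0$ sufficiently large in terms
of $D$.

\subsection{Partial averages and local coordinates}
We may assume that $\E\|H(\omega,\cdot)\|_p^p<\infty$. Split $H$ into
$O(1/\sigma)$ pieces by a smooth partition in frequency, and conjugate
the pieces of negative frequency. It then suffices to treat $H$ with
spectrum in $[M,(1+\sigma)M]$, where $N/8\leq M\leq4N$.

Choose a Schwartz function $\chi$ on $\R^D$, with spectrum in the unit
cube, such that $|\chi|\geq1$ on $[-R-1,R+1]^D$. Write $\E_k$ for
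conditional expectation with respect to $\F_k$, and $\E_A,\PP_A$ for
conditioning on an atom $A$. Define the martingale
\[
 F_k(P)=\chi(P_1,\ldots,P_D)\,\E_k\big[H(\cdot,P(Y))\big].
\]
For $y\in[-1,1]$ and a polynomial $Q$, put
\[
 w_{j,k}=\max(M2^{-jk},1),\qquad
 \norm Q_{y,k}=\max_{0\leq j\leq D}w_{j,k}|Q^{(j)}(y)|.
\]
The unit ball of this norm has volume $V_k=c\prod_jw_{j,k}^{-1}$,
independent of $y$. The quantity that we iterate is
\[
 a_k=V_k^{-1}\,\E\int_{\R^d}|F_k(P)|^p\,dP.
\]
Fix a block with first level $k$, and put $m=k+L$. Since
$V_m/V_k\leq\Lambda$, Jensen's inequality gives
\begin{equation}\label{eq:trivial}
 a_k\leq\Lambda a_m.
\end{equation}

To improve this we use a maximal function of Peetre type \cite{Peetre},
\[
 F^*(P)(\omega)=\sup_Q
 \frac{|F_m(P+Q)(\omega)|}{1+\sigma\norm Q_{Y(\omega),m}}.
\]
It matters that the loss in the first part of the next lemma is
polynomial in $p$.

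\begin{lemma}\label{lem:peetre}
Fix $\omega$, and put $y=Y(\omega)$.
\begin{enumerate}
\item[(i)] There is a function $W\geq(F^*)^p$ with
$\int W\leq C(p/\sigma)^d\int|F_m|^p$ and with $W(P+Q)\leq CW(P)$
whenever $\norm Q_{y,m}\leq1$.
\item[(ii)] If $M|Q(y)|\leq1$ and $\norm{Q-Q(y)}_{y,m}\leq C\sigma$, then
\[
 |F_m(P+Q)-e^{iMQ(y)}F_m(P)|\leq C'\sigma F^*(P).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Use the coordinates $z_j=w_{j,m}P^{(j)}(y)$, in which
$\|\cdot\|_{y,m}$ is the maximum norm $|z|$. On the atom of $\F_m$
containing $\omega$, we have $|Y-y|\leq2^{1-m}$ and
\[
 P(Y)=\sum_jz_j\frac{(Y-y)^j}{j!\,w_{j,m}}.
\]
The cutoff $\chi$ does not depend on $z_0$. It follows that $F_m$, as a
function of $z$, has spectrum in $[1,1+\sigma]\times[-C,C]^D$.

The integrable function $F_m^p$ has spectrum in $[-Cp,Cp]^d$. Its
reproducing formula and the inequality $\sigma\leq p$ give
\[
 |F_m(z)|^p\leq W(z):=Cp^d\int|F_m(z')|^p(1+\sigma|z-z'|)^{-d-1}\,dz'.
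\]
We have $W(z+h)\leq(1+\sigma|h|)^{d+1}W(z)$ and $p\geq d+1$. This proves
(i).

For (ii), put $G=e^{-iz_0}F_m$. Then $G=G*\Phi$, where
$\Phi(h)=\sigma\Phi_0(\sigma h_0,h_1,\ldots,h_D)$ for a fixed Schwartz
function $\Phi_0$. The integral of $(1+\sigma|h|)|\partial_j\Phi(h)|$ is
$O(\sigma)$ for $j=0$ and $O(1)$ for $j\geq1$. Since
$|G(z+h)|\leq(1+\sigma|h|)F^*(z)$, we obtain
$|\partial_0G|\leq C\sigma F^*(z)$ and $|\partial_jG|\leq CF^*(z)$
within bounded distance of $z$. Integrate along the segment from $P$ to
$P+Q$.
\end{proof}

\subsection{A pair of coherent polynomials}
Where $F_k(P)\ne0$, define
\[
 g_P=\frac{F_m(P)}{F_k(P)},\qquad X_P=\frac{F^*(P)}{|F_k(P)|},\qquad
 Z_P=|g_P-1|^2+(X_P-1)^2.
\]
We call $P$ \emph{coherent at $\omega$} if $F_k(P)(\omega)\ne0$ and
$\E_lZ_P(\omega)\leq\sigma^2$ for all $k\leq l<m$.

\begin{lemma}\label{lem:pair}
Suppose that the block is regular, and put $y=Y(\omega)$. If $P$ and
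$P+Q$ are coherent at $\omega$ and $\norm Q_{y,m}\leq\sigma^D$, then
$\norm Q_{y,k}\leq1$.
\end{lemma}
\begin{proof}
Suppose not. Put $[Q]_l=M\max_j2^{-jl}|Q^{(j)}(y)|$ and $c_1=2^{-D-3}$.
The hypothesis gives $|Q^{(j)}(y)|\leq\sigma^D$ for all $j$, so
$[Q]_k>1$, while $[Q]_m\leq\sigma^D<c_1$. Let $l\in[k,m)$ be the largest
level with $[Q]_l>c_1$. Since $[Q]_l\leq2^D[Q]_{l+1}$ and
$[Q]_l\leq2^{D(m-l)}[Q]_m$,
\begin{equation}\label{eq:level}
 c_1<[Q]_l\leq1/8,\qquad 2^{l-m}\leq C\sigma.
\end{equation}
Let $A$ be the atom of $\F_l$ containing $\omega$. We estimate the pair
kernel
\[
 \mathcal K=\E_A\big[g_{P+Q}\,\overline{g_P}\big]
\]
in two ways. Coherence and the Cauchy--Schwarz inequality give
$|\mathcal K|\geq1-3\sigma$.

For the upper bound, note that $F_k(P)$ and $F_k(P+Q)$ are constant on
$A$. Exchanging the two polynomials if necessary, assume that
$\zeta=F_k(P)/F_k(P+Q)$ has modulus at most one. For $y'\in Y(A)$,
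Taylor's formula and \eqref{eq:level} give $M|Q(y')|\leq e^2/8<1$ and
\[
 M2^{-jm}|Q^{(j)}(y')|\leq C2^{j(l-m)}\leq C\sigma,\qquad
 |Q^{(j)}(y')|\leq C\sigma^D\qquad(j\geq1).
\]
So Lemma~\ref{lem:peetre}(ii) applies at every point of $A$, and
$g_{P+Q}=\zeta e^{iMQ(Y)}g_P+O(\sigma X_P)$ there. Using the coherence
of $P$ once more, we conclude that
\begin{equation}\label{eq:kernel}
 1-3\sigma\leq|\mathcal K|\leq|\E_Ae^{iMQ(Y)}|+C\sigma.
\end{equation}

We now show that the last average has definite cancellation. Because
$M|Q(y)|<c_1$, the maximum defining $[Q]_l$ is attained at some
$j\geq1$. For every real $s$, it follows that
$M|Q(t)-s|\geq c$ at some point $t$ with $|t-y|\leq2^{1-l}$. By
\eqref{eq:spread}, with $\PP_A$-probability at least $1/2$, the point
$Y$ is farther than $\gamma2^{-l}$ from every complex root $z$ of
$Q-s$. In that event $|t-z|\leq5\gamma^{-1}|Y-z|$ for each root, and so
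$M|Q(Y)-s|\geq c\gamma^D$. Apply this with $s=Q(Y')$, where $Y'$ is an
independent copy of $Y$ under $\PP_A$. Since $\cos u\leq1-u^2/4$ for
$|u|\leq2$,
\[
 |\E_Ae^{iMQ(Y)}|^2=\E\cos\big(MQ(Y)-MQ(Y')\big)\leq1-c\gamma^{2D}.
\]
This contradicts \eqref{eq:kernel} when $c_0$ in \eqref{eq:sigma} is
small enough.
\end{proof}

\subsection{One regular block}
\begin{lemma}\label{lem:block}
If the block is regular, then $a_k\leq C(L/\gamma)^Ca_m$.
\end{lemma}
\begin{proof}
We first prove that, for each $P$,
\begin{equation}\label{eq:dichotomy}
 |F_k(P)|^p\leq\E_k\Big[\big(\Lambda^{-1}
   +CL^2\one_{\{P\text{ coherent}\}}\big)F^*(P)^p\Big].
\end{equation}
Fix an atom $A\in\F_k$ on which $F_k(P)\ne0$, and write $X=X_P$. If
$\E_AX^p\geq\Lambda$, the first term suffices. Assume that
$\E_AX^p<\Lambda$.

We have $\E_Ag_P=1$ and $X\geq|g_P|$, so $\E_AX\geq1$ and
\[
 \E_AZ_P\leq2(\E_AX^2-1)\leq2(\Lambda^{2/p}-1)\leq CL/p.
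\]
By Doob's maximal inequality and \eqref{eq:sigma},
\begin{equation}\label{eq:doob}
 \PP_A(P\text{ is not coherent})\leq\frac{CL}{p\sigma^2}
 \leq\frac C{C_0L^2}.
\end{equation}
Next, integrating the tail bound
$\PP_A(X>e^t)\leq\min(1,\Lambda e^{-pt})$ gives
$\E_A(X-1)_+^2\leq C(L/p)^2$. By the Cauchy--Schwarz inequality,
\[
 \frac1p\leq\E_A\Big(X-1+\frac1p\Big)_+
 \leq\frac{CL}p\,\PP_A\Big(X>1-\frac1p\Big)^{1/2}.
\]
Thus $\PP_A(X^p\geq1/4)\geq cL^{-2}$. If $C_0$ is large,
\eqref{eq:doob} shows that $P$ is coherent on at least half of this
event. This proves \eqref{eq:dichotomy}.

Now fix $\omega$, and tile $\R^d$ by translates of the box
$\{\norm Q_{Y(\omega),m}\leq\sigma^D/2\}$. Each tile has volume
$c\sigma^{Dd}V_m$. By Lemma~\ref{lem:pair}, the polynomials in one tile
that are coherent at $\omega$ occupy volume at most $V_k$. The function
$W$ of Lemma~\ref{lem:peetre}(i) is constant on each tile up to a factor
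$C$, so
\[
 \int_{\{P\text{ coherent at }\omega\}}F^*(P)^p\,dP
 \leq C\sigma^{-Dd}\frac{V_k}{V_m}\int W.
\]
Integrate \eqref{eq:dichotomy} in $P$ and $\omega$, and use
$\Lambda^{-1}\leq V_k/V_m$. The result is
$a_k\leq CL^2\sigma^{-Dd}(p/\sigma)^da_m$. By \eqref{eq:sigma}, the
constant has the stated form.
\end{proof}

\subsection{Iteration}
Since $\gamma=2^{-\sqrt L}$, the constant in Lemma~\ref{lem:block} is at
most $2^{\eta L}$ for all sufficiently large $L$. From now on, constants
may also depend on $\eta$, $L$, and $R$. Apply Lemma~\ref{lem:block} to
the regular blocks and \eqref{eq:trivial} to the others. This gives
\[
 a_0\leq2^{\eta KL}\Lambda^{b(L,N)}a_{KL}
 \leq CN^\eta\Lambda^{b(L,N)}a_{KL}.
\]
At the last level, $w_{j,KL}\leq4$ for $j\geq1$, so $V_{KL}\geq c/N$.
Jensen's inequality, followed by integration in the constant coefficient
of $P$, yields $a_{KL}\leq CN\,\E\|H(\omega,\cdot)\|_p^p$.

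At the first level, $V_0=cM^{-d}$, and $F_0=\chi\,T_YH$ has spectrum in
$[-CN,CN]^d$. The Plancherel--P\'olya inequality gives
\[
 \sum_{B\in\mathcal B_N(R)}\sup_B|T_YH|^p
 \leq\sum_B\sup_B|F_0|^p\leq CN^d\int|F_0|^p\leq Ca_0.
\]
These three bounds together prove \eqref{eq:linear}.\qed

\begin{thebibliography}{99}

\bibitem{ARW}
A. Algom, F. Rodriguez Hertz, and Z. Wang,
\emph{Polynomial Fourier decay and a cocycle version of Dolgopyat's
method for self conformal measures}, arXiv:2306.01275.

\bibitem{BS}
S. Baker and T. Sahlsten,
\emph{Spectral gaps and Fourier dimension for self-conformal measures
with overlaps}, arXiv:2306.01389.

\bibitem{Bourgain}
J. Bourgain,
\emph{Averages in the plane over convex curves and maximal operators},
J. Analyse Math. \textbf{47} (1986), 69--85.

\bibitem{BIK}
F. Brokering Pinilla, A. Iosevich, and B. Krause,
\emph{Pointwise convergence of ergodic averages along integer Cantor
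sets}, arXiv:2607.16064.

\bibitem{CGY}
M. Chen, S. Guo, and T. Yang,
\emph{A multi-parameter cinematic curvature}, arXiv:2306.01606.

\bibitem{CSWZ}
A. Cohen, P. Shmerkin, H. Wang, and D. Zakharov,
\emph{Spread-out Furstenberg sets II: general configurations and fractal
restricted projections}, arXiv:2610.13682.

\bibitem{DJ}
S. Dyatlov and L. Jin,
\emph{Dolgopyat's method and the fractal uncertainty principle},
Anal. PDE \textbf{11} (2018), 1457--1485.

\bibitem{Erdos}
P. Erd\H os,
\emph{On the smoothness properties of a family of Bernoulli
convolutions}, Amer. J. Math. \textbf{62} (1940), 180--186.

\bibitem{GSSY}
D. Galicer, S. Saglietti, P. Shmerkin, and A. Yavicoli,
\emph{$L^q$ dimensions and projections of random measures},
Nonlinearity \textbf{29} (2016), 2609--2640.

\bibitem{Hochman}
M. Hochman,
\emph{Some problems on the boundary of fractal geometry and additive
combinatorics}, in: Recent developments in fractals and related fields,
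Birkh\"auser, 2017, 129--174.

\bibitem{Kahane}
J.-P. Kahane,
\emph{Sur la distribution de certaines s\'eries al\'eatoires},
Bull. Soc. Math. France, M\'em. \textbf{25} (1971), 119--122.

\bibitem{Keleti}
T. Keleti,
\emph{Small union with large set of centers}, arXiv:1701.02762.

\bibitem{Laba}
I. \L aba,
\emph{Maximal operators and decoupling for $\Lambda(p)$ Cantor
measures}, arXiv:1808.05657.

\bibitem{LP}
I. \L aba and M. Pramanik,
\emph{Maximal operators and differentiation theorems for sparse sets},
Duke Math. J. \textbf{158} (2011), 347--411.

\bibitem{OS}
T. Orponen and P. Shmerkin,
\emph{Spread-out Furstenberg sets I: the sticky case}, arXiv:2610.13677.

\bibitem{Peetre}
J. Peetre,
\emph{On spaces of Triebel--Lizorkin type},
Ark. Mat. \textbf{13} (1975), 123--130.

\bibitem{RdF}
J. L. Rubio de Francia,
\emph{Maximal functions and Fourier transforms},
Duke Math. J. \textbf{53} (1986), 395--404.

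\bibitem{Shmerkin}
P. Shmerkin,
\emph{On the exceptional set for absolute continuity of Bernoulli
convolutions}, Geom. Funct. Anal. \textbf{24} (2014), 946--958.

\bibitem{SS}
P. Shmerkin and V. Suomala,
\emph{New bounds on Cantor maximal operators}, arXiv:2106.14818.

\bibitem{Solomyak}
B. Solomyak,
\emph{Fourier decay for self-similar measures},
Proc. Amer. Math. Soc. \textbf{149} (2021), 3277--3291.

\bibitem{Tsujii}
M. Tsujii,
\emph{On the Fourier transforms of self-similar measures},
Dyn. Syst. \textbf{30} (2015), 468--484.

\bibitem{Wei}
X. Wei,
\emph{Translation continuity for the local bilinear circular maximal
operator}, arXiv:2611.12273.

\bibitem{Wolff}
T. Wolff,
\emph{Local smoothing type estimates on $L^p$ for large $p$},
Geom. Funct. Anal. \textbf{10} (2000), 1237--1288.

\end{thebibliography}
\end{document}
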